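\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Nm}{\mathrm N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sums}{\sideset{}{^*}\sum}

\title[Gaussian primes with a palindromic coordinate]{Infinitely many primes are a square plus the square of a palindrome}
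\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every base $g\ge 2$, we prove an asymptotic formula for the number of prime values $a^2+p^2\le x$ in which $p$ is a base $g$ palindrome. Their number has order $x^{3/4}/\log x$. This is the analogue for palindromes of the theorem of Friedlander and Iwaniec on $a^2+b^4$.
\end{abstract}

\maketitle

\section{Introduction}
Fix an integer $g\ge 2$. A positive integer has \emph{length} $L$ if it can be written as
$$
\sum_{0\le i<L}\delta_ig^i,\qquad\text{with digits } 0\le\delta_i\le g-1\text{ and }\delta_{L-1}\ne0.
$$

\begin{definition}
Such an integer is a \emph{base $g$ palindrome} if $\delta_i=\delta_{L-1-i}$ for every $i$.
\end{definition}

Like the squares, the palindromes have about $\sqrt Y$ elements up to $Y$, and the classical questions about squares can be asked of them. Much is known on the additive side. Following Banks \cite{Ba}, Cilleruelo, Luca and Baxter \cite{CLB} showed that three palindromes suffice to represent every positive integer when $g\ge5$. The remaining bases were settled in \cite{RSS}, and Zakharov \cite{Z} showed that the sums of two palindromes have density zero. Less is known about their relation to the primes. Almost all palindromes are composite \cite{BHS,Col}, infinitely many are squarefree \cite{JK}, and infinitely many have at most six prime factors \cite{TP}.

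Friedlander and Iwaniec \cite{FrI} found the asymptotic number of primes $a^2+b^2$ in which $b$ is a square. We prove the corresponding theorem in which $b$ is a palindrome. Throughout, $p$ denotes a base $g$ palindrome and $\ell$ a prime. Let $\chi$ be the nonprincipal character modulo $4$, and put
$$
\psi(b)=\prod_{\ell\nmid b}\Big(1-\frac{\chi(\ell)}{\ell-1}\Big).
$$

\begin{theorem}\label{main}
Let $g\ge2$. As $x\to\infty$, with $a$ running over the positive integers,
$$
\big|\{(a,p):\ a^2+p^2\le x,\ a^2+p^2\text{ is prime}\}\big|=\frac{1+o(1)}{\log x}\sum_{a^2+p^2\le x}\psi(p),
$$
and the last sum has order $x^{3/4}$. In particular, infinitely many primes are the sum of a square and the square of a base $g$ palindrome.
\end{theorem}

Fouvry and Iwaniec \cite{FoI} proved a formula of this shape for $b$ in any set with at least $Y(\log Y)^{-C}$ elements up to $Y$. Pratt \cite{P} treated integers missing three decimal digits, of which there are about $Y^{0.845}$. Merikoski \cite{M} treated sets with $Y^{4/5+\varepsilon}$ elements, under a mild divisibility condition. The exponent $1/2$ is reached in \cite{FrI}, and by Heath-Brown and Li \cite{HL} for squares of primes, by arguments that rest on the arithmetic of squares.

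Our framework comes from these papers. The linear sums are handled as in \cite{FoI}. The bilinear sums are reduced, as in \cite{FoI,FrI}, to congruences $p_2\equiv\rho p_1\pmod\Delta$. For palindromes of size $X$, a mean square estimate handles moduli $\Delta$ below $X^{1/2}$, while the diagonal terms force $\Delta$ to exceed $X^{1/2}$. So that method gives nothing here.

Two new arguments overcome this. First, we divide one Gaussian variable into sectors and residue classes, as in \cite{FrI}, but we make the division finer by a power of $X$ and use a power of $g$ as the modulus. The extra conditions fall on the first and last digits of the palindromes. The digits in between see only a modulus just above $X^{1/2}$, and Cauchy's inequality now misses by an arbitrarily small power of $X$. Second, a weight built from a block of inner digits improves Cauchy's inequality by a fixed power of $X$. The result is a bilinear estimate with arbitrary coefficients, Proposition \ref{II}, from which Harman's method \cite{H} produces the primes.

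The theorem does not show that infinitely many palindromes are themselves prime, and we do not see how to prove that.

We write $e(\alpha)=e^{2\pi i\alpha}$, $\|\alpha\|$ for the distance to the nearest integer, and $\tau$ for the divisor function. A star restricts a sum to reduced residues. For a finitely supported function $F$ on $\Z$, we put $\widehat F(\alpha)=\sum_bF(b)e(\alpha b)$ and $F(S)=\sum_{b\in S}F(b)$. The constants $c>0$ depend only on $g$ and may change from line to line, and $\varepsilon>0$ is arbitrarily small. Implied constants may depend on $g$ and on all other fixed parameters, unless we say otherwise.

\section{The starting point}

\subsection{Families of palindromes}
Fix $j_0\ge1$. Let $L$ be large, and put
$$
X=g^L,\qquad n=\lfloor L/2\rfloor,\qquad c_i=g^i+g^{L-1-i}\quad(0\le i<n).
$$
A \emph{family} consists of the palindromes of length $L$ for which $\delta_0,\dots,\delta_{j_0-1}$ are prescribed, as well as the middle digit if $L$ is odd. A random member of the family is
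$$
p=p_0+\sum_{j_0\le i<n}\delta_ic_i,
$$
where $p_0$ is fixed and the $\delta_i$ are independent and uniform in $\{0,\dots,g-1\}$. Let $w(b)$ be the probability that $p=b$. Fix a smooth, even, compactly supported function $V\ge0$ that is constant near $0$. Theorem \ref{main} will be deduced from the following statement.

\begin{prop}\label{family}
For every family, as $L\to\infty$,
$$
\sum_{\substack{a,b\in\Z\\ a^2+b^2\ \mathrm{prime}}}w(b)V(a/X)=\frac{X\int V}{2\log X}\Big(\sum_bw(b)\psi(b)+o(1)\Big).
$$
\end{prop}

We compare $w$ with denser distributions. For $j_0<k\le n$, put $G_k=(g^2-1)g^k$. Let $w_k$ be the distribution of $p+G_km$, where $m$ is independent of $p$ and uniform among the integers of $[0,Xg^{-2k})$. Both $w$ and $w_k$ are supported in $[X/g,2X]$. Since $p+G_km$ determines $p$ modulo $g^k$, we have
\begin{equation}\label{sup}
\max w\ll X^{-1/2},\qquad \max w_k\ll g^k/X\le X^{-1/2}.
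\end{equation}
Moreover $\widehat w_k=\widehat w\,\Phi_k$, where $\Phi_k(\alpha)=\E\,e(\alpha G_km)$ satisfies
\begin{equation}\label{Phi}
|\Phi_k(\alpha)|\le\min\Big(1,\frac{g^{2k}}{X\|G_k\alpha\|}\Big),\qquad
1-\Phi_k\Big(\frac u{G_k}+\theta\Big)\ll|\theta|Xg^{-k}\quad(u\in\Z).
\end{equation}
We shall use the parameters
$$
I=\lfloor C_1\log L\rfloor,\qquad j=\lfloor0.16L\rfloor,\qquad J=\lfloor0.18L\rfloor,\qquad 0<\kappa\le10^{-3}.
$$
Here $C_1$ is a large constant, and $\kappa$ is any fixed number that is sufficiently small in terms of $g$. The theorem of Fouvry and Iwaniec applies to $w_I$, so our task is to show that $f=w-w_I$ is negligible.

\subsection{Three lemmas on digits}
The first lemma is essentially a bound of Banks and Shparlinski \cite{BS}.

\begin{lemma}\label{class}
For $d\le2X$, each of $w$ and $w_k$ gives mass $O(d^{-1/2})$ to every residue class modulo $d$.
\end{lemma}
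\begin{proof}
It is enough to treat $w$. Choose $0\le m\le n$ with $g^m\asymp(X/d)^{1/2}$, and put $d'=(d,g^m)$. A palindrome in the given class has at most $g^m/d'$ possible strings of last $m$ digits. Each string confines it to an interval of length $Xg^{-m}$ and to a class modulo $dg^m/d'$. So there are at most $g^m+X/(dg^m)\ll(X/d)^{1/2}$ such palindromes.
\end{proof}

\begin{lemma}\label{free}
If $\sum_{i<n}m_ic_i=0$ with integers $|m_i|\le2g-2$, then every $m_i$ is $0$.
\end{lemma}
\begin{proof}
The polynomial $\sum m_i(T^i+T^{L-1-i})$ vanishes at $g$ and at $1/g$. By Gauss's lemma it equals $(gT^2-(g^2+1)T+g)\sum u_iT^i$ with integers $u_i$. Suppose that $U=\max|u_i|\ge1$, and take the first $i$ with $|u_i|=U$. The coefficient of $T^{i+1}$ then has absolute value at least
$$(g^2+1)U-gU-g(U-1)\ge g^2-g+1>2g-2,$$
a contradiction.
\end{proof}

The third lemma follows the method of Konyagin \cite{K} and Col \cite{Col}. Put
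$$
\phi(\alpha)=\frac1g\sum_{0\le\delta<g}e(\delta\alpha),\qquad \Pi(\alpha)=\prod_{L/4\le i<n}|\phi(c_i\alpha)|.
$$

\begin{lemma}\label{small}
There is $\eta=\eta(g)\in(0,1/100]$ such that, if $\theta$ lies within $X^{-0.8}$ of a multiple of $g^{-J}$, then
$$
\sum_{\substack{q\le X^\eta,\ (q,g)=1\\ q\nmid g^2-1}}\frac1q\ \sums_{h\bmod q}\Pi\Big(\theta+\frac hq\Big)\ll\exp(-c\sqrt L).
$$
\end{lemma}
\begin{proof}
For $i\ge L/4$ we have $g^J\mid c_i$ and $c_i\le X^{3/4}$. Replacing $\theta$ by $0$ therefore changes $\Pi$ by $O(LX^{-0.05})$, which is harmless. We have $|\phi(\alpha)|\le\exp(-c\|\alpha\|^2)$ and $gc_{i+1}-c_i=(g^2-1)g^i$. Hence
$$
\Pi(\alpha)\le\exp\Big(-c\sum_{L/4\le i<n-1}\|g^i\beta\|^2\Big),\qquad\text{where }\beta=(g^2-1)\alpha.
$$
Restrict to $Q<q\le2Q$. Then $\beta$ lies in the set $\mathcal F$ of nonzero fractions modulo $1$ whose denominator is at most $2Q$ and coprime to $g$, and each $\beta$ arises at most $g^2-1$ times. Let $m$ be least with $g^m\ge4Q^2$. The range of $i$ contains $H\gg L/m\gg1/\eta$ disjoint blocks of length $m$. Multiplication by $g$ permutes $\mathcal F$, so H\"older's inequality gives
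$$
\sum_q\sums_h\Pi(h/q)\ll\sum_{\beta\in\mathcal F}\exp\Big(-cH\sum_{0\le i<m}\|g^i\beta\|^2\Big).
$$
Let $u_i\in[-1/2,1/2)$ be congruent to $g^i\beta$ modulo $1$. The integers $gu_i-u_{i+1}$ with $i<m$ lie in $[-g,g]$. They determine $\beta$ to within less than $g^{-m}$, and hence determine it in $\mathcal F\cup\{0\}$. If the $i$th of them is nonzero, then $|u_i|\ge1/(2g)$. Thus, for small $\eta$, the last sum is at most
$$
(1+2g\exp(-cH))^m-1\ll Q^{1/2}\exp(-cH).
$$
After division by $Q$ this is $\ll Q^{-1/2}\exp(-cL/\log2Q)\ll\exp(-c\sqrt L)$. It remains to sum over dyadic $Q$.
\end{proof}

As a consequence,
\begin{equation}\label{fd}
f(d\Z)=\frac1d\sum_{h\bmod d}\widehat f(h/d)\ll\exp(-c\sqrt L)\qquad(d\le2^I).
\end{equation}
Indeed, $h/d=u/g^I+h'/q$ with $(q,gh')=1$ and $q\le 2^I=L^{O(1)}$. If $q\mid g^2-1$, then $\widehat f(h/d)=0$ by \eqref{Phi}. Otherwise we use $|\widehat f|\le2\Pi$ and Lemma \ref{small}.

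\section{The linear sums}
For a nonzero ideal $\fn$ of $\Z[i]$, with norm $\Nm\fn$, put
$$
\cA(\fn)=\sum_{(b+ia)=\fn}w(b)V(a/X),\qquad \cB(\fn)=\sum_{(b+ia)=\fn}w_I(b)V(a/X),\qquad\cE=\cA-\cB.
$$
These functions vanish unless $\Nm\fn\asymp X^2$. We need the large sieve inequality of Fouvry and Iwaniec \cite{FoI} (see also \cite[\S2]{M}): for any complex numbers $\gamma_m$,
\begin{equation}\label{roots}
\sum_{Q<q\le2Q}\ \sum_{\varrho^2+1\equiv0\bmod q}\Big|\sum_{m\le M}\gamma_me\Big(\frac{\varrho m}q\Big)\Big|^2\ll(Q+M)\sum_{m\le M}|\gamma_m|^2.
\end{equation}

\begin{prop}\label{I}
Let $A>0$. If $C_1$ is large enough in terms of $A$, then
$$
\sum_{\Nm\fd\le X^{3/2-4\kappa}}\Big|\sum_{\fk}\cE(\fd\fk)\Big|\ll XL^{-A}.
$$
\end{prop}
\begin{proof}
Write $\fd=u\fd'$, where $u$ is the largest positive integer dividing $\fd$, and let $q=\Nm\fd'$. Then $\fd'=\{b+ia:a\equiv\varrho b\bmod q\}$ for a root $\varrho$ of $\varrho^2+1\equiv0\pmod q$. By Poisson summation in $a$,
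$$
\sum_\fk\cE(\fd\fk)=\frac X{uq}\sum_{k\in\Z}\widehat V\Big(\frac{kX}{uq}\Big)\sum_bf(ub)e\Big(\frac{\varrho kb}q\Big),
$$
where $\widehat V$ is the Fourier transform on $\mathbb R$. By \eqref{fd} and Lemma \ref{class}, the terms with $k=0$ contribute
$$
\ll XL\sum_{u\le X}\frac{|f(u\Z)|}u\ll XL\big(\exp(-c\sqrt L)+2^{-I/2}\big).
$$
For the other terms fix $u$, and take dyadic ranges $Q<q\le2Q$ and $H<\pm k\le2H$. The decay of $\widehat V$ allows us to assume that $H\le uQX^{\varepsilon-1}$. Mellin inversion separates $k$ from $q$ in $\widehat V$ at bounded cost. We then collect the terms with a given $m=|k|b\ll QX^\varepsilon$. By \eqref{sup} and the divisor bound, the resulting coefficients satisfy $\sum|\gamma_m|^2\ll HX^{-1/2+\varepsilon}$. There are $O(Q)$ pairs $(q,\varrho)$, so Cauchy's inequality and \eqref{roots} bound the contribution by
$$
\ll\frac X{uQ}\,Q^{1/2}\big(QHX^{-1/2+2\varepsilon}\big)^{1/2}\ll X^{1/4+2\varepsilon}(Q/u)^{1/2}\ll X^{1-2\kappa+2\varepsilon}u^{-3/2}.
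$$
Summing over $u$, $Q$ and $H$ finishes the proof.
\end{proof}

\section{The bilinear sums}
This section proves our main estimate.

\begin{prop}\label{II}
Let $A>0$, and let $C_1$ be large enough in terms of $A$ and $g$. If $|\alpha|,|\beta|\le1$, then
$$
\sum_{\fu}\ \sum_{X^{1/2+2\kappa}\le\Nm\fv\le X^{0.81}}\alpha(\fu)\beta(\fv)\cE(\fu\fv)\ll XL^{-A}.
$$
\end{prop}

\subsection{The reduction to congruences}
Let $X^{1/2+\kappa}\le N\le X^{0.81}$. We split $f$ into two parts $F$, and write each as $F(b)=\E\,F_0(b-t)$ for a random integer $t$.

\smallskip
\noindent{\bf Case A:} $F=w-w_J$. Put $R=g^j$, and write $p=t+s$ with
$$
t=p_0+\sum_{j_0\le i<j}\delta_ic_i,\qquad s=\sum_{j\le i<n}\delta_ic_i.
$$
Let $F_0$ be the distribution of $s$ minus that of $s+G_Jm$, with $m$ as in the definition of $w_J$. Let $r$ be the largest power of $g$ with $r^2\le NX^{-1/2-\kappa}$. Then $r\le X^{0.155}$, so $r\mid R$.

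\smallskip
\noindent{\bf Case B:} $F=w_J-w_I$. Put $R=r=1$, $t=0$ and $F_0=F$.

\smallskip
In both cases $F_0$ is supported on the multiples of $R$ in $[0,2X/R]$. We put $K=N/r^2\ge X^{1/2+\kappa}$; in Case A we have $K\asymp X^{1/2+\kappa}$. Let $t_1,t_2$ be independent copies of $t$. For $1\le\Delta\le X$ and $\theta\in\mathbb R^2$, define
$$
D(\Delta,\theta)=\sums_{\rho\bmod\Delta}\E\,\Big|\sum_{t_2+s_2\equiv\rho(t_1+s_1)\bmod\Delta}F_0(s_1)F_0(s_2)e(\theta_1s_1+\theta_2s_2)\Big|,
$$
where the inner sum runs over $s_1,s_2$.

If $b_2\equiv\rho b_1\pmod\Delta$ has a reduced solution $\rho$, then $(b_1,\Delta)=(b_2,\Delta)$, and this common value bounds the number of solutions. So for any $\sigma\ge0$,
\begin{equation}\label{ratio}
\sums_{\rho\bmod\Delta}\ \sum_{b_2\equiv\rho b_1\bmod\Delta}\sigma(b_1)\sigma(b_2)\le\sum_{d\mid\Delta}d\,\sigma(d\Z)^2.
\end{equation}
Since $\E|F_0(b-t)|\le(w+w_J+w_I)(b)$, Lemma \ref{class} gives
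\begin{equation}\label{trivial}
D(\Delta,\theta)\ll\tau(\Delta).
\end{equation}
We call a Gaussian integer \emph{primitive} if its two coordinates are coprime.

\begin{lemma}\label{disp}
For every $A$ there is $B=B(A,g)$ with the following property. Suppose that
\begin{equation}\label{goal}
\sum_{1\le k\le2K}D(rk,\theta)\ll KL^{-B}\qquad\text{whenever }|\theta_1|,|\theta_2|\le L^BR/X.
\end{equation}
Let $|\beta|\le1$ be supported on the primitive $\zeta\in\Z[i]$ with $N<|\zeta|^2\le2N$. Let $\alpha$ be supported on the $\xi\in\Z[i]$ with $|\xi|^2\le M$, where $M\asymp X^2/N$. Then
$$
\Big|\sum_{\xi,\zeta}\alpha(\xi)\beta(\zeta)F(\re\xi\zeta)\Big|^2\ll NL^{-A}\sum_\xi|\alpha(\xi)|^2.
$$
\end{lemma}
\begin{proof}
Divide the $\zeta$ into $O(r^2)$ cells, by confining $\arg\zeta$ to an interval of length at most $1/r$ and fixing the point $(\re\zeta:\im\zeta)$ of the projective line over $\Z/r\Z$. Fix a smooth compactly supported $W\ge0$ on $\mathbb C$ that equals $1$ on the unit disc. Apply Cauchy's inequality to the sum over $\xi$ and over the cells. Since $r^2K=N$, it suffices to show that
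\begin{equation}\label{pairs}
\sum_{\zeta_1,\zeta_2}\Big|\sum_\xi W(\xi/\sqrt M)F(\re\xi\zeta_1)F(\re\xi\zeta_2)\Big|\ll KL^{-A},
\end{equation}
where $\zeta_1,\zeta_2$ lie in the same cell. For such a pair, $\Delta=|\im\bar\zeta_1\zeta_2|$ equals $rk$ for an integer $0\le k\le2K$.

If $k=0$, then $\zeta_1=\zeta_2$. By \eqref{sup} and the divisor bound in $\Z[i]$, these pairs contribute $\ll X^{1+\varepsilon}\sum_bF(b)^2\ll X^{1/2+\varepsilon}$, which is acceptable.

Let $k\ge1$. The map $\xi\mapsto(\re\xi\zeta_1,\re\xi\zeta_2)$ sends $\Z[i]$ bijectively onto a sublattice of $\Z^2$ of index $\Delta$. By primitivity, this lattice projects onto $\Z$ in each coordinate. It is therefore $\{b_2\equiv\rho b_1\bmod\Delta\}$ for a reduced residue $\rho$. Let $\xi(\mathbf b)$ denote the inverse map, extended linearly to $\mathbb R^2$. We claim:

\smallskip
\noindent$(*)$ \emph{Given $\Delta$, $\rho$, $T\ge1$ and $\mathbf b\in\mathbb R^2$ with $|\mathbf b|\asymp X$, only $O(T^2)$ pairs $(\zeta_1,\zeta_2)$ with these values of $\Delta,\rho$ satisfy $|\xi(\mathbf b)|\ll T\sqrt M$.}

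\smallskip
Indeed, $\mathbf u=(\re\zeta_1,\re\zeta_2)$ and $\mathbf v=(\im\zeta_1,\im\zeta_2)$ form a basis of the lattice, and $\mathbf b=(\re\xi)\mathbf u-(\im\xi)\mathbf v$. So $\det(\mathbf u,\mathbf b)$ and $\det(\mathbf v,\mathbf b)$ are $O(T\sqrt M\Delta)$. Both vectors thus lie in a fixed rectangle centred at $0$, with sides $O(\sqrt N)$ and $O(T\sqrt M\Delta/X)$, and hence with area $O(T\Delta)$. As it contains a basis, this rectangle contains $O(T)$ lattice points. This proves $(*)$.

Now let $T=L^{B_0}$, with $B_0$ large in terms of $A$ and $g$. By $(*)$ with $1$ in place of $T$, together with \eqref{ratio} and Lemma \ref{class}, each $k$ contributes $O(\tau(rk))$ to \eqref{pairs}. Since $\tau(r)\ll L^{g}$, we may discard the $k\le K/T$.

For $k>K/T$ we have $|\xi(\mathbf s)|\ll|\mathbf s|\sqrt N/\Delta\ll T\sqrt M\,|\mathbf s|R/X$. Fix $\mathbf t=(t_1,t_2)$. Multiplying by a smooth cutoff and expanding in a Fourier series, we get
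$$
W\Big(\frac{\xi(\mathbf t+\mathbf s)}{\sqrt M}\Big)=\sum_{\mathbf l\in\Z^2}\gamma_{\mathbf l}\,e\Big(\frac{R\,\mathbf l\cdot\mathbf s}{4X}\Big),\qquad\gamma_{\mathbf l}\ll\frac{T^4}{(1+|\mathbf l|)^4},
$$
for $\mathbf s\in[0,2X/R]^2$. The left side vanishes on this square unless $|\xi(\mathbf b)|\ll T\sqrt M$ at the point $\mathbf b=\mathbf t+(X/R,X/R)$, and $|\mathbf b|\asymp X$ in both cases. By $(*)$, the contribution of $k$ to \eqref{pairs} is therefore
$$
\ll T^6\sum_{\mathbf l}(1+|\mathbf l|)^{-4}D\Big(rk,\frac{R\,\mathbf l}{4X}\Big).
$$
We sum over $k$, using \eqref{goal} for $|\mathbf l|\le L^B$ and \eqref{trivial} for the other $\mathbf l$. This gives \eqref{pairs} when $B$ is large.
\end{proof}

\subsection{Case A}

\begin{lemma}\label{A}
In Case A, \eqref{goal} holds for every $B$.
\end{lemma}
\begin{proof}
Here
\begin{equation}\label{F0}
\widehat F_0(\alpha)=(1-\Phi_J(\alpha))\prod_{j\le i<n}\phi(c_i\alpha).
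\end{equation}

\noindent{\bf Step 1: the primes dividing $g$.} Write $k=k_0q$, where every prime factor of $k_0$ divides $g$, and $(q,g)=1$. The sum of $\tau(k_0)/k_0$ over such $k_0>Z$ is $O(Z^{-1/2})$. By \eqref{trivial}, we may therefore assume that $k_0\le L^{O(1)}$. Then $Rk_0\mid g^J$.

Split $\rho$ into $\rho_0\bmod rk_0$ and $\rho_1\bmod q$. Since $r$ divides $s_1$ and $s_2$, the inner sum in $D$ is empty unless $t_2\equiv\rho_0t_1\pmod r$. This leaves at most $k_0(t_1,r)^{1/2}(t_2,r)^{1/2}$ values of $\rho_0$. Accordingly, put
$$
\nu(b)=(b,r)^{1/2}\,\mathbb P(t=b).
$$
The variable $t$ takes $\asymp R$ equally likely values, and $t\bmod R$ is uniform in a class modulo $g^{j_0}$. Hence
\begin{equation}\label{nu}
\sum_b\nu(b)\ll\sum_{d\mid r}d^{-1/2}\ll1,\qquad\sum_b\nu(b)^2\ll\frac{\tau(r)}R.
\end{equation}

We detect both congruences with additive characters. On the multiples of $R$, every character modulo $rk_0$ has the form $s\mapsto e(us/(Rk_0))$ with $0\le u<k_0$. We sort the characters modulo $q$ by their exact denominator $d$, and note that a residue modulo $d$ has $q/d$ lifts. This gives
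$$
D(rk,\theta)\le k_0\sum_{0\le u_1,u_2<k_0}\ \sum_{d\mid q}D^*(d),
$$
where, with $\vartheta_i=\theta_i+u_i/(Rk_0)$,
$$
D^*(d)=\frac1d\ \sums_{\rho\bmod d}\ \sum_{t_1,t_2}\nu(t_1)\nu(t_2)\Big|\sums_{h\bmod d}e\Big(\frac{h(t_2-\rho t_1)}d\Big)\widehat F_0\Big(\vartheta_1-\frac{\rho h}d\Big)\widehat F_0\Big(\vartheta_2+\frac hd\Big)\Big|.
$$
Take the geometric mean of this bound and \eqref{trivial}, and sum over $q$. We see that it suffices to prove, for each fixed $k_0,u_1,u_2$, that
\begin{equation}\label{enough}
\sum_{d\le2K,\ (d,g)=1}\frac{\tau(d)}dD^*(d)^{1/2}\ll\exp(-c\sqrt L).
\end{equation}

\noindent{\bf Step 2: $d\le X^\eta$.} Put $S_i(d)=\sum_h^*|\widehat F_0(\vartheta_i+h/d)|$. By \eqref{nu} we have $D^*(d)\ll S_1(d)S_2(d)/d$, so the term of \eqref{enough} is $\ll(S_1(d)+S_2(d))/d$. Since $|\widehat F_0|\le2\Pi$, Lemma \ref{small} disposes of the $d\nmid g^2-1$. If $d\mid g^2-1$, then \eqref{Phi} and \eqref{F0} give $S_i(d)\ll L^BRg^{-J}\ll X^{-0.01}$.

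\smallskip
\noindent{\bf Step 3: $d>X^\eta$.} The trigonometric polynomial $y=|\phi|^2$ has degree $g-1$, and its coefficients are nonnegative with sum $1$. Also
$$
\int_0^1y=\frac1g,\qquad\int_0^1y^2=\frac{2g^2+1}{3g^3}>\frac2{3g}.
$$
As $0\le y\le1$, we have $y\le(1+y)(y-y^2/2)$. The whole saving will come from the fact that
$$
\gamma:=g\int_0^1(1+y)\int_0^1\Big(y-\frac{y^2}2\Big)<\frac{2(g+1)}{3g}\le1.
$$
Let $H=\lfloor\eta L/8\rfloor$, so that $3^H\le X^{\eta/4}$. With $y_i=y(c_i\alpha)$, define
\begin{align*}
\Omega(\alpha)&=\prod_{j\le i<j+H}(1+y_i)=\sum_m\Omega_me(m\alpha),\\
\Xi(\alpha)&=\prod_{j\le i<j+H}\Big(y_i-\frac{y_i^2}2\Big)\prod_{j+H\le i<n}y_i=\sum_m\Xi_me(m\alpha).
\end{align*}
Both are nonnegative, and $|\widehat F_0|^2\le4\Omega\Xi$. Their frequencies are $O(X)$, and $\sum|\Omega_m|\le2^H$, $\sum|\Xi_m|\le(3/2)^H$.

Remove the absolute values in $D^*(d)$ by means of unimodular coefficients $\epsilon_\rho(t_1,t_2)$, and put
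$$
\Gamma_\rho(h)=\sum_{t_1,t_2}\epsilon_\rho(t_1,t_2)\nu(t_1)\nu(t_2)e\big(h(t_2-\rho t_1)/d\big).
$$
Cauchy's inequality in $\rho$ and $h$ gives $D^*(d)\le4U_1(d)U_2(d)$, where
\begin{align*}
U_1(d)^2&=\frac1d\ \sums_\rho\sums_h\Xi\Big(\vartheta_1-\frac{\rho h}d\Big)\Xi\Big(\vartheta_2+\frac hd\Big),\\
U_2(d)^2&=\frac1d\ \sums_\rho\sum_{h\bmod d}\Omega\Big(\vartheta_1-\frac{\rho h}d\Big)\Omega\Big(\vartheta_2+\frac hd\Big)|\Gamma_\rho(h)|^2.
\end{align*}
The first double sum factors, and we extend both factors to all residues. In the second we expand, sum over $h$, and use \eqref{ratio}. We obtain
$$
U_1(d)\le d^{1/2}\sum_{d\mid m}|\Xi_m|,\qquad U_2(d)\le\sum_{d'\mid d}d'^{1/2}\sigma(d'\Z),
$$
where
$$
\sigma(b)=\sum_{t-t'+m=b}\nu(t)\nu(t')|\Omega_m|.
$$
The function $\sigma$ is supported on $|b|\ll X$ and has total mass $O(2^H)$. We now average over $Q<d\le2Q$. As in \cite{TP}, we separate the zero frequencies and apply the divisor bound to the others:
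\begin{align*}
\frac1Q\sum_dU_1(d)&\ll X^\varepsilon\big(Q^{1/2}\Xi_0+Q^{-1/2}(3/2)^H\big),\\
\frac1Q\sum_dU_2(d)&\ll X^\varepsilon\big(Q^{1/2}\sigma(0)+2^H\big).
\end{align*}
By Lemma \ref{free}, the constant term of $\Xi$ is the product of the constant terms of its factors, and likewise for $\Omega$. The same lemma shows that $\sigma(0)=\Omega_0\sum_b\nu(b)^2$. Thus
$$
\Xi_0=Rg^{-n}\Big(\frac\gamma{1+1/g}\Big)^H,\qquad\sigma(0)\ll\frac{X^\varepsilon}R\Big(1+\frac1g\Big)^H.
$$
For $X^\eta\le Q\ll X^{1/2+\kappa}$, and with $R\asymp X^{0.16}$, the product of the two averages is therefore
\begin{align*}
&\ll X^{3\varepsilon}\big(QX^{-1/2}\gamma^H+2^HQ^{1/2}RX^{-1/2}+3^HR^{-1}+3^HQ^{-1/2}\big)\\
&\ll X^{3\varepsilon}\big(X^\kappa\gamma^H+X^{-\eta/4}\big).
\end{align*}
Since $\gamma<1$ and $\kappa$ is small in terms of $g$, this is $O(X^{-\kappa})$. By Cauchy's inequality, the range $Q<d\le2Q$ contributes $O(X^{-\kappa/3})$ to \eqref{enough}. This completes the proof.
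\end{proof}

\subsection{Case B}

\begin{lemma}\label{B}
In Case B, \eqref{goal} holds provided that $C_1$ is large enough in terms of $B$.
\end{lemma}
\begin{proof}
Put $S(q)=\sum_{i=1,2}\sum^*_{h\bmod q}|\widehat F(\theta_i+h/q)|^2$. Additive characters and the inequality $|uv|\le|u|^2+|v|^2$ give $D(\Delta,\theta)\le\sum_{q\mid\Delta}S(q)$. So we must show that $\sum_{q\le2N}S(q)/q\ll L^{-B}$.

For $X^{1/4}\le Q\le2N$, the classical large sieve and \eqref{sup} give
$$
\sum_{Q<q\le2Q}\frac{S(q)}q\ll\frac{Q^2+X}Q\,X^{-0.82}\ll X^{-0.01}.
$$
Let $q\le X^{1/4}$, and recall that $\widehat F=\widehat w(\Phi_J-\Phi_I)$. If $q\nmid G_J$, then both $\Phi_J$ and $\Phi_I$ are $O(X^{-0.39})$ at $\theta_i+h/q$, by \eqref{Phi}. These $q$ contribute $O(X^{-1/2})$.

If $q\mid G_J$, then $w$ gives mass $O(1/q)$ to each class modulo $q$, because $p\bmod g^J$ is uniform in a class modulo $g^{j_0}$. Parseval's identity then gives $\sum_{h\bmod q}|\widehat w(\theta_i+h/q)|^2\ll1$, so $S(q)\ll1$. If moreover $q\mid G_I$, then \eqref{Phi} improves this to $S(q)\ll L^{2B}g^{-2I}$. If $q\nmid G_I$, then $q\ge2^I$. Since $\sum_{q\mid G_J}q^{-1/2}\ll1$, the divisors of $G_J$ contribute $O(L^{2B}g^{-2I}+2^{-I/2})$.
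\end{proof}

\subsection{Proof of Proposition \ref{II}}
Passing to generators and to dyadic ranges, we must bound sums
$$
\sum_{|\xi|^2\ll X^2/N_0}\ \sum_{N_0<|\zeta|^2\le2N_0}\alpha(\xi)\beta(\zeta)f(\re\xi\zeta)V(\im(\xi\zeta)/X)
$$
with $X^{1/2+2\kappa}\ll N_0\le X^{0.81}$. On the support of $f$, the last factor agrees with a fixed smooth function of $\xi\zeta/X$ having compact support in $\mathbb C^\times$. Fourier inversion on the group $\mathbb C^\times$ removes it at bounded cost.

Write $\zeta=u\zeta'$ with $u\ge1$ and $\zeta'$ primitive. Then $u$ divides both coordinates of $\xi\zeta$. By Lemma \ref{class} and the divisor bound, the terms with $u>X^{\kappa/3}$ contribute $\ll\sum_uX^{1+\varepsilon}u^{-3/2}\ll X^{1-\kappa/7}$.

For each smaller $u$, apply Lemma \ref{disp} to both parts of $f$, with variables $u\xi$ and $\zeta'$ and with $N=N_0/u^2$. Its hypothesis holds by Lemmas \ref{A} and \ref{B}. As $\sum|\alpha|^2\ll X^2/N_0$, the contribution of $u$ is $O(Xu^{-1}L^{-A/2})$. We sum over $u$ and $N_0$, and rename $A$.\qed

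\section{The proofs of Proposition \ref{family} and Theorem \ref{main}}

\subsection{The sieve}
We use Propositions \ref{I} and \ref{II} with a large absolute constant $A$, and fix $C_1$ accordingly. A condition $h_1(\fu)<h_2(\fv)$, for real functions $h_1,h_2$, may be inserted in Proposition \ref{II} at the cost of a factor $O(L)$. To see this, replace the values of $h_1,h_2$ by their ranks in a common ordering, which are at most $X^3$, and expand the indicator function of an interval in additive characters.

Call $\log\Nm\fn/\log X^2$ the \emph{size} of $\fn$. The ideals in the support of $\cA+\cB$ have size $1+o(1)$, and Proposition \ref{II} covers the $\fv$ whose size lies in
$$
\mathcal W=[1/4+\kappa,\ 0.405].
$$
Call an ideal \emph{rough} if all its prime factors have size at least $0.15$. Order the prime ideals by norm, breaking ties arbitrarily. The next lemma is the usual first step of Harman's sieve \cite[Chapter 3]{H}.

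\begin{lemma}\label{rough}
Let $|\lambda|\le1$ be supported on the rough ideals of size at most $0.7$. Then
$$
\sum_\fm\lambda(\fm)\sum_{\fk\ \mathrm{rough}}\cE(\fm\fk)\ll XL^{-2}.
$$
\end{lemma}
\begin{proof}
Detect the roughness of $\fk$ by $\sum\mu(\fd)$, where $\fd=\fp_1\cdots\fp_m$ divides $\fk$ and $\fp_1>\dots>\fp_m$ have size less than $0.15$. Put $Y=X^{3/2-4\kappa}$. The product $\fm\fd$ determines both factors, so Proposition \ref{I} handles the terms with $\Nm(\fm\fd)\le Y$.

In any other term, let $s$ be least with $\Nm(\fm\fp_1\cdots\fp_s)>Y$. Put $\fu=\fm\fp_1\cdots\fp_{s-1}$ and $\fv=\fm\fk/\fu$. Summing the M\"obius function over the primes after $\fp_s$ leaves the condition that $\fp_s$ is the least prime factor of $\fv$. We obtain a bilinear sum in $\fu,\fv$ with bounded coefficients. Its variables are linked only by $\Nm\fu\,\Nm\fp_s>Y$ and, when $s>1$, by $\fp_s<\fp_{s-1}$. The size of $\fu$ lies in $(0.6-2\kappa,\,0.75-2\kappa]$, so the size of $\fv$ lies in $\mathcal W$. Proposition \ref{II} now applies.
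\end{proof}

\begin{lemma}\label{primes}
For large $L$ we have $\sum_\fp\cE(\fp)\ll\kappa X/L$, with an implied constant independent of $\kappa$.
\end{lemma}
\begin{proof}
Let $\mathcal M$ be the set of rough ideals with at most two prime factors, counted with multiplicity, whose size is within $3\kappa$ of $1/2$. Call a rough ideal \emph{special} if it has a divisor in $\mathcal M$. We first show that
\begin{equation}\label{special}
\sum_{\fn\ \mathrm{special}}(\cA+\cB)(\fn)\ll\kappa X/L.
\end{equation}
Fix $p$ and $\fm\in\mathcal M$. Consider the points $p+G_Im+ia$ with $0\le m<Xg^{-2I}$ and $|a|\le CX$, where $V$ is supported in $[-C,C]$. Let $\fd$ be coprime to $G_I$, with $\Nm\fd\le X^{0.1}$. Those points which are divisible by $\fm\fd$ lie in $G_I$ cosets of a square lattice of side $G_I\Nm(\fm\fd)^{1/2}\le X^{0.6}$, and they fill these cosets within a rectangle whose sides exceed $X^{0.9}$. Their proportion is thus $(1+O(X^{-0.3}))/\Nm(\fm\fd)$. The upper bound sieve, followed by averaging over $p$, gives
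$$
\sum_{\fk\ \mathrm{rough}}\cB(\fm\fk)\ll\frac X{L\,\Nm\fm},
$$
with a constant depending only on $g$ and $V$. The prime ideal theorem gives $\sum_{\fm\in\mathcal M}1/\Nm\fm\ll\kappa$. Since $\cA+\cB=\cE+2\cB$, Lemma \ref{rough} yields \eqref{special}.

Now put $\lambda(\fm)=\mu(\fm)$ if $\fm$ is rough, has size at most $0.7$, and has at most two prime factors, each of size at most $1/2$. Put $\lambda(\fm)=0$ otherwise. Let $\Theta(\fn)=\sum_{\fm\mid\fn}\lambda(\fm)$. By Lemma \ref{rough},
\begin{equation}\label{theta}
\sum_{\fn\ \mathrm{rough}}\Theta(\fn)\cE(\fn)\ll XL^{-2}.
\end{equation}

The same bound holds for the part of this sum in which $\fn$ has a divisor with size in $\mathcal W$. Indeed, list the prime factors of $\fn$ in order; there are at most six. Classify $\fn$ by their number, by which of them coincide, and by the position of the size of each subproduct relative to $1/4+\kappa$, $0.405$, $1/2$ and $0.7$. There are boundedly many classes, and $\Theta$ is constant and bounded on each. In a class with a subproduct in $\mathcal W$, take one such subproduct as $\fv$ and its complement as $\fu$. The class is defined by boundedly many inequalities of the permitted kind, so Proposition \ref{II} applies.

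Consider finally a rough $\fn$ of size $1+o(1)$ that is not special and has no divisor with size in $\mathcal W$. Each prime factor is \emph{small}, of size below $1/4+\kappa$, or \emph{large}, of size above $0.405$. Two small factors have total size at least $0.3$, and hence more than $0.405$. So three small factors have total size above $0.6075$, and five have total size above $1.0125$. The possibilities are as follows.
\begin{itemize}
\item[i)] No large factor. Then there are exactly four small factors. The product of any two lies in $\mathcal M$, which is excluded.
\item[ii)] One large factor. Then there are at most two small factors, so the large one has size above $1/2-3\kappa$. As $\fn$ is not special, this size exceeds $1/2$. Thus $\Theta(\fn)$ is the sum of $\mu$ over all divisors of the product of the small factors. It is $1$ if $\fn$ is prime and $0$ otherwise.
\item[iii)] Two large factors and no small one. As $\fn$ is not special, exactly one of them has size at most $1/2$. So $\Theta(\fn)=0$.
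\item[iv)] Two large factors and one small factor $\fp$. Each large factor has size at most $0.445+o(1)$, and its product with $\fp$ has size at most $0.595+o(1)$. The product of the two large factors has size above $0.7$. The divisors counted by $\Theta$ therefore cancel in pairs $\fm,\fm\fp$, and $\Theta(\fn)=0$.
\end{itemize}
So $\Theta$ is the indicator function of the primes on these ideals, and every prime of size $1+o(1)$ is among them. The lemma now follows from \eqref{special} and \eqref{theta}.
\end{proof}

\subsection{Proof of Proposition \ref{family}}
Fouvry and Iwaniec \cite[Theorem 1]{FoI} proved that, for any complex numbers $|\lambda_b|\le1$ and any $A>0$,
$$
\sum_{\substack{a,b\ge1\\a^2+b^2\le y}}\lambda_b\big(\Lambda(a^2+b^2)-\psi(b)\big)\ll_A\frac y{(\log y)^A},
$$
where $\Lambda$ is the von Mangoldt function. By \eqref{sup}, we have $w_I\ll L^{O(1)}/X$. Since $V$ is even and constant near $0$, the weight $V(a/X)$ is a smooth function of $b/X$ and $(a^2+b^2)/X^2$. We may therefore insert it by Fourier expansion in the first variable and partial summation in the second. Higher prime powers and the terms with $a=0$ contribute $O(X^\varepsilon)$. Hence
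$$
\sum_\fp\cB(\fp)=\frac{X\int V}{2\log X}\Big(\sum_bw_I(b)\psi(b)+o(1)\Big).
$$
Next, $\psi(b)=\psi(1)\sum_{d\mid b}\psi_0(d)$, where $\psi_0$ is multiplicative and supported on the squarefree integers, with $\psi_0(\ell)=\chi(\ell)/(\ell-1-\chi(\ell))$. In particular, $\psi_0(d)\ll d^{-3/4}$. Lemma \ref{class} shows that the means of $\psi$ under $w$ and $w_I$ are bounded. Together with \eqref{fd}, it also gives
$$
\sum_bf(b)\psi(b)=\psi(1)\sum_{d\le2X}\psi_0(d)f(d\Z)=o(1).
$$
The left side of Proposition \ref{family} equals $\sum_\fp\cA(\fp)+O(1)$. By Lemma \ref{primes}, the proposition therefore holds with $O(\kappa)+o(1)$ in place of $o(1)$. Since $\kappa$ is arbitrarily small, we are done.\qed

\subsection{Proof of Theorem \ref{main}}
Both $\psi(b)$ and $1/\psi(b)$ are $\ll\sum_{d\mid b}1/d$. By Lemma \ref{class} with $j_0=1$, this last function has bounded mean over the palindromes of any given length. By Cauchy's inequality, the mean of $\psi$ is then $\asymp1$. It follows that $\sum_{a^2+p^2\le x}\psi(p)\asymp x^{3/4}$.

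Fix a small $\varepsilon>0$. For each $p\le\sqrt x$, the upper bound sieve shows that $a^2+p^2$ is prime for
$$
\ll\frac{\sqrt x}{\log x}\sum_{d\mid p}\frac1d
$$
values of $a\le\sqrt x$. So the lengths $L$ with $g^L\le\varepsilon\sqrt x$ contribute $O(\varepsilon^{1/2}x^{3/4}/\log x)$ to each side of the theorem.

The remaining lengths satisfy $\varepsilon\sqrt x<g^L\le g\sqrt x$. Divide their palindromes into families, taking $j_0=j_0(\varepsilon)$ so large that each family lies in an interval of length $\varepsilon\sqrt x$. The number of families is bounded in terms of $\varepsilon$ and $g$. Within a family, the bound $\max(x-p^2,0)^{1/2}$ for $|a|$ varies by $O(\sqrt{\varepsilon x})$. We may therefore bound the indicator function of $a^2+p^2\le x$ above and below by functions $V(a/X)$, taken from a finite set depending only on $\varepsilon$ and $g$, whose values of $X\int V$ differ by $O(\sqrt{\varepsilon x})$.

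Apply Proposition \ref{family} to each family, and note that $2\log X\sim\log x$. Adding the results gives the formula of the theorem with relative error $O(\varepsilon^{1/2})+o(1)$, where the implied constant depends only on $g$. Letting $\varepsilon\to0$ completes the proof.\qed

\end{document}
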